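\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\Z{\mathbb Z}
\def\KL{\mathrm{KL}}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cD{\mathcal D}
\def\cA{\mathcal A}

\begin{document}

\title{Phase separation and the Lifshitz--Slyozov bound\\
for Kawasaki dynamics in infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study lattice gases on $\Z^d$, $d\geq2$, subject to Kawasaki dynamics at fixed temperature and without a reservoir, on time scales beyond nucleation. Lifshitz--Slyozov theory predicts that such a gas separates into domains of size $t^{1/3}$, so that its excess free energy per site $E(t)$ decays like $t^{-1/3}$. We prove one half of this prediction in time-averaged form: $\int_0^TE(t)^2\,dt\geq cT^{1/3}$ for every ergodic initial law with density in the coexistence region. The bound is derived from a single static hypothesis. We verify the hypothesis for the standard lattice gas at \emph{all subcritical temperatures}, and for the gas with two types of particles of den Hollander, Nardi and Troiani at low temperature.

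For the standard lattice gas we prove two further results. At every temperature and density, the law at time $t$ converges to the equilibrium state with that density, which in the coexistence region is the mixture of gas and liquid given by the lever rule. At low temperature, the $t^{-1/3}$ bound holds, up to logarithms, for local observables, namely, the density of domain walls plus the mean-square supersaturation.

\medskip\noindent
{\it MSC2020.} 60K35, 82C22, 82C26.\\
{\it Key words and phrases.} Kawasaki dynamics, multi-type particle systems, phase separation, coarsening, free energy dissipation, contours.
\end{abstract}

\section{Introduction and main results}
\label{S1}

A supersaturated gas condenses in two stages. First it waits for critical droplets to appear. Afterwards the droplets deplete the gas and compete for particles, and the pattern of the two phases becomes ever coarser. For Kawasaki dynamics the first stage is understood in detail in the limit of low temperature. Finite boxes with an open boundary were treated by den Hollander, Olivieri and Scoppola~\cite{dHOS} and Bovier, den Hollander and Nardi~\cite{BdHN} for one type of particle, and by den Hollander, Nardi and Troiani~\cite{dHNT} for two types. Large closed boxes were treated by Bovier, den Hollander and Spitoni~\cite{BdHS} and Baldassarri et al.~\cite{B1,B2}. These works either keep the gas supersaturated by means of a reservoir, or stop when the first large droplet has formed. The second stage is posed as an open problem in \cite[Section 1.1]{B1}.

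The prediction for the second stage goes back to Lifshitz and Slyozov~\cite{LS}; see Huse~\cite{Hu} for Kawasaki dynamics. Domains of size $\ell$ create differences of order $1/\ell$ in the chemical potential, and hence currents of order $1/\ell^2$. This gives $d\ell/dt\approx\ell^{-2}$, or $\ell\approx t^{1/3}$. The domain walls carry a free energy of order $1/\ell\approx t^{-1/3}$ per site.

In the present paper we work directly with the particle system on $\Z^d$ at fixed temperature. We prove that the phases do separate, and that on average over time the free energy decays no faster than $t^{-1/3}$. We do not follow individual droplets. Instead, we compare the free energy that the system releases with the distance over which it transports particles.

The model is defined in Section~\ref{S1.1}, the notation in Section~\ref{S1.2} and the coexistence region in Section~\ref{S1.3}. The theorems are stated in Section~\ref{S1.4}, compared with earlier work in Section~\ref{S1.5}, and proved in Section~\ref{S2}.

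\subsection{Kawasaki dynamics in infinite volume}
\label{S1.1}

Let $d\geq2$. A configuration $\eta$ assigns to each $x\in\Z^d$ a value $\eta_x$, which is either $0$ (a vacancy) or one of finitely many particle types. The formal Hamiltonian is
\begin{equation}
H(\eta)=-\sum_{\{x,y\}\colon|x-y|=1}U(\eta_x,\eta_y)+\sum_x\Delta(\eta_x),
\end{equation}
with $U$ symmetric and $U(0,\cdot)=\Delta(0)=0$. Write $\eta^{xy}$ for $\eta$ with the values at $x$ and $y$ interchanged. At inverse temperature $\beta$, the move $\eta\to\eta^b=\eta^{xy}$ across a nearest-neighbor bond $b=\{x,y\}$ occurs at rate
\begin{equation}
c_b(\eta)=1_{\{\eta_x=0\text{ or }\eta_y=0\}}\,e^{-\beta[H(\eta^b)-H(\eta)]_+}.
\end{equation}
These rates define a Feller process \cite{Li}. They do not depend on $\Delta$, because particles are conserved. We write $\mu_t$ for the law at time $t$. \emph{Throughout, $\mu_0$ is translation invariant and ergodic, with particle density $\rho=\mu_0(\eta_0\neq0)\in(0,1)$.} A product measure $\mu_0$ describes a quench from infinite temperature.

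We have two examples in mind, both with binding energy $-U<0$.
\begin{itemize}
\item[] \emph{Model I} is the standard lattice gas: one type, $U(1,1)=U$ and $\Delta(1)=\Delta$.
\item[] \emph{Model II} is the gas of \cite{dHNT}: two types, $U(1,2)=U$, $U(1,1)=U(2,2)=0$ and $\Delta(i)=\Delta_i$.
\end{itemize}

\subsection{Notation}
\label{S1.2}

The letter $\mu$ denotes a translation-invariant probability measure, $\mu(F)$ an expectation and $\KL$ relative entropy. Distances are in the supremum norm unless stated otherwise. Constants $c,C\in(0,\infty)$ may depend on the model, on $\beta$ and on $\rho$, and may change from line to line.

\begin{definition}
(a) $B_r=\{1,\dots,r\}^d$, and $\bar\eta_r$ is the fraction of occupied sites in $B_r$.\\
(b) $\pi_r$ is the Gibbs measure in $B_r$ with empty boundary condition.\\
(c) The excess free energy per site of $\mu$ is
\begin{equation}
E(\mu)=\lim_{N\to\infty}N^{-d}\,\KL(\mu|_{B_N}\mid\pi_N),
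\end{equation}
and $E(t)=E(\mu_t)$.
\end{definition}

\noindent
The limit exists and does not depend on the boundary condition. It equals $\beta$ times the specific energy, minus the specific entropy, plus the pressure. It is bounded and lower semicontinuous in $\mu$, and it vanishes precisely when $\mu$ is a Gibbs measure \cite[Chapter 15]{G88}.

\begin{definition}
\label{defcont}
(a) Each bond between an occupied and a vacant site is bisected by a closed unit face of the dual lattice. A contour $\gamma$ is a connected component of the union of these faces. We write $\gamma\in\eta$ when $\gamma$ is a contour of $\eta$.\\
(b) $|\gamma|$ is the number of faces of $\gamma$, and $V(\gamma)$ is its set of dual vertices. A finite contour is the boundary of a unique finite set of sites $S(\gamma)$, and $|S(\gamma)|\leq|\gamma|^2$.\\
(c) $w_K(\mu)$ is the probability that a given dual vertex lies on a contour with more than $K$ faces.
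\end{definition}

\begin{definition}
\label{defg}
For Model I, put
\begin{equation}
a_x=\exp\Big[\beta\Big(U\sum_{y\sim x}\eta_y-\Delta\Big)\Big],\qquad
q_x=(1-\eta_x)a_x,\qquad g_x=\eta_x-q_x,
\end{equation}
where the sum runs over the nearest neighbors of $x$. With $e_1$ the first unit vector, put
\begin{equation}
s(\mu)=|\mu(g_0\,g_{2e_1})|.
\end{equation}
\end{definition}

\noindent
In a Gibbs measure, $g_x$ has mean zero given all other sites, and so $s=0$. If the chemical potential is raised by a small amount $h$, then this conditional mean is of order $h$. Thus, $s(\mu)$ measures the \emph{mean-square supersaturation}.

\subsection{Coexistence region}
\label{S1.3}

Model I is the Ising model with coupling $U/4$, and $\Delta=dU$ corresponds to zero field. For $\Delta\neq dU$ the Gibbs measure is unique. For $\Delta=dU$ the translation-invariant Gibbs measures are the mixtures of a gas $\nu_-$ and a liquid $\nu_+$ \cite{Bo06,Ra}. Their densities satisfy $\rho_-<\rho_+$ when $\beta>\beta_c$. Given $\beta$ and $\rho$, we always choose $\Delta$ such that a translation-invariant Gibbs measure with density $\rho$ exists. This measure is unique and is denoted by $\nu_\rho$. For $\rho\in(\rho_-,\rho_+)$ we have $\Delta=dU$ and
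\begin{equation}
\label{lever}
\nu_\rho=\frac{\rho_+-\rho}{\rho_+-\rho_-}\,\nu_-+\frac{\rho-\rho_-}{\rho_+-\rho_-}\,\nu_+.
\end{equation}

In Model II, distribute the activation energies evenly over the bonds. The bonds of type $00$, $12$, $0i$ and $ii$ then have energies
\begin{equation}
\label{bonds}
0,\qquad\frac{\Delta_1+\Delta_2}{2d}-U,\qquad\frac{\Delta_i}{2d},\qquad\frac{\Delta_i}{d}.
\end{equation}
Fix $\Delta_1\in(0,2dU)$. When $\Delta_1+\Delta_2=2dU$, which for $d=2$ is the boundary of the metastable region of \cite{dHNT}, the ground states are the empty configuration and the two checkerboards, and the Peierls condition holds. Pirogov--Sinai theory, in the form given by Zahradn\'ik~\cite{Za}, therefore yields the following. For $\beta$ large there is a $\Delta_2=\Delta_2(\beta)$, tending to $2dU-\Delta_1$ as $\beta\to\infty$, for which the translation-invariant Gibbs measures are the mixtures of a gas $\nu_-$ and of the average $\nu_+$ of two checkerboard phases. In both, all contours are finite and each site lies in finitely many sets $S(\gamma)$. A positive fraction of the sites lie in none, and these sites are vacant under $\nu_-$ and occupied under $\nu_+$. We use this value of $\Delta_2$, and again write $\rho_-<\rho_+$ for the particle densities.

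In both models the \emph{coexistence region} is $\rho\in(\rho_-,\rho_+)$.

\subsection{Main theorems}
\label{S1.4}

Our first theorem identifies the final state.

\begin{theorem}
\label{tconv}
Consider Model I with any $\beta>0$ and $\rho\in(0,1)$. Then $E(t)\downarrow0$ and $\mu_t\to\nu_\rho$ weakly as $t\to\infty$. If $\mu_0$ is a product measure, then $E(t)\leq C(\log t)^{-1/d}$ for $t\geq2$.
\end{theorem}

The bound on the speed of coarsening holds for any number of types, subject to one hypothesis. It says that a state which looks homogeneous on scale $r$ must pay for walls at spacing $r$.
\begin{itemize}
\item[(H)] There are $\sigma,\delta>0$ and $r_0\in\mathbb N$ such that, for all $r\geq r_0$ and all $\mu$,
\[
\mu(|\bar\eta_r-\rho|)\leq\delta\quad\Longrightarrow\quad E(\mu)\geq\sigma/r.
\]
\end{itemize}
The \emph{domain size} at time $t$ is defined as
\begin{equation}
\ell(t)=\min\{r\geq r_0\colon\,\mu_t(|\bar\eta_r-\rho|)\leq\delta\}.
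\end{equation}

\begin{theorem}
\label{tLS}
Assume {\rm(H)}.\\
(a) There is a $c=c(d,\sigma,\delta)>0$ such that, for all $T$ large enough,
\begin{equation}
\label{LSbound}
\int_0^TE(t)^2\,dt\geq c\,T^{1/3}.
\end{equation}
In particular, $\limsup_{t\to\infty}t^{1/3}E(t)>0$.\\
(b) $\ell(t)\geq\sigma/E(t)$ for all $t$, and $\ell(t)=o(t^{1/2})$ as $t\to\infty$.\\
(c) If $E(t)=O(t^{-1/3})$, then $E(t)\asymp t^{-1/3}$ and $\ell(t)\asymp t^{1/3}$ as $t\to\infty$.
\end{theorem}

\begin{theorem}
\label{tH}
Hypothesis {\rm(H)} holds throughout the coexistence region\\
(a) for Model I and every $\beta>\beta_c$;\\
(b) for Model II and every $\beta$ large enough.
\end{theorem}

Free energy is not a local observable. Our last theorem shows that the slow decay is visible locally.

\begin{theorem}
\label{twalls}
There are $\alpha,\tau_0>0$, depending only on $d$, such that the following holds for Model I with $\beta U\geq\tau_0$ and $\rho\in(\rho_-,\rho_+)$. Put $w(t)=w_{\lceil\alpha\log t\rceil}(\mu_t)$ and $s(t)=s(\mu_t)$. Then, for all $T$ large enough,
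\begin{equation}
\label{wallbound}
\int_2^T[w(t)+s(t)]^2\,dt\geq c\,\frac{T^{1/3}}{(\log T)^{10}},
\end{equation}
whereas in equilibrium $w_{\lceil\alpha\log t\rceil}(\nu_\rho)\leq1/t$ and $s(\nu_\rho)=0$. Consequently, with $\|\cdot\|_B$ the total variation distance of the marginals on $B$,
\begin{equation}
\label{TV}
\limsup_{t\to\infty}\,t^{1/3}(\log t)^5\,\|\mu_t-\nu_\rho\|_{B_{\lceil\log t\rceil}}>0.
\end{equation}
\end{theorem}

\begin{remark}
Lifshitz--Slyozov theory predicts $w(t)\approx t^{-1/3}$ and $s(t)\approx t^{-2/3}$. By \eqref{wallbound}, the much weaker estimate $s(t)=O(t^{-1/3-\varepsilon})$ for some $\varepsilon>0$ would give the bound for the wall density alone.
\end{remark}

\begin{remark}
In Model II both types are conserved. If their densities are those of a mixture of $\nu_-$ and $\nu_+$, then $E(t)$ is the excess over the least free energy compatible with the conservation laws. This is the case of interest. Otherwise $E(t)$ stays bounded away from zero.
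\end{remark}

\subsection{Discussion}
\label{S1.5}

{\bf 1.} Theorems~\ref{tconv}--\ref{twalls} cover densities arbitrarily close to $\rho_-$, where the gas is metastable, as well as deep quenches. For Model I in the coexistence region, they say that the supersaturation is eventually exhausted, that the domain size tends to infinity, and that a fixed window ends up in gas or in liquid with the probabilities in \eqref{lever}. They also say that if $E(t)=t^{-a+o(1)}$, then $a\leq\frac13$. To our knowledge, this is the first rigorous bound with the Lifshitz--Slyozov exponent for a lattice gas subject to Kawasaki dynamics.

\medskip\noindent
{\bf 2.} The plan of the proof of Theorem~\ref{tLS} is due to Kohn and Otto~\cite{KO}, who proved the analogue of \eqref{LSbound} for the deterministic Cahn--Hilliard equation; see also \cite{CNO,DP}. They combine a dissipation inequality with an interpolation inequality. In a particle system the energy is not monotone, and the perimeter is dominated by thermal fluctuations. We therefore apply their plan to the law of the system. Hypothesis (H) takes the place of their interpolation inequality, and is obtained from surface-order large deviations. The price is that $E(t)$ contains an entropy, which a priori could reflect correlations that no local measurement detects. Theorem~\ref{twalls} excludes this. Its proof needs no estimate on mixing times in the presence of interfaces.

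\medskip\noindent
{\bf 3.} The use of free energy as a Lyapunov function for lattice gases goes back to Holley~\cite{Ho} and Georgii~\cite{G79}. It shows that limit points of $\mu_t$ are canonical Gibbs measures, i.e., mixtures of Gibbs measures over all chemical potentials. Theorem~\ref{tconv} shows that only one chemical potential survives, and gives a rate. The key estimate, Proposition~\ref{pHWI}, is in the spirit of the HWI inequality of Otto and Villani~\cite{OV} and the two-block estimate of Guo, Papanicolaou and Varadhan~\cite{GPV}. Other results on Kawasaki dynamics at phase coexistence concern the spectral gap in a box \cite{CCM} and the motion of a single droplet as the temperature tends to zero \cite{GL}.

\medskip\noindent
{\bf 4.} We use three further classical tools. The observable $g_x$ is a form of Widom's insertion formula \cite{Wi}. Lemma~\ref{lmove} is an $L^1$-version of the moving particle lemma \cite{SY}, and its proof uses an idea of Quastel~\cite{Qu}. Section~\ref{S2.6} uses the Kirkwood--Salsburg equations for polymers \cite{GK}, which in our setting hold only approximately.

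\medskip\noindent
{\bf 5.} We do not prove the full $t^{1/3}$ law. Like the bound of Kohn and Otto, \eqref{LSbound} is one-sided and averaged over time. By Theorem~\ref{tLS}(c), the missing estimate is $E(t)=O(t^{-1/3})$, for which we only have the logarithmic substitute in Theorem~\ref{tconv}. Removing $s(t)$ from \eqref{wallbound} is also open, and so is the analogue of Theorem~\ref{tconv} for Model II, where fully packed regions cannot move.

\section{Proof of main theorems}
\label{S2}

Sections~\ref{S2.1}--\ref{S2.2} contain the tools. Theorems~\ref{tLS} and \ref{tH} are proved in Sections~\ref{S2.3}--\ref{S2.4}, which do not rely on Section~\ref{S2.2}. Theorems~\ref{tconv} and \ref{twalls} are proved in Sections~\ref{S2.5}--\ref{S2.6}.

\subsection{Dissipation and transport}
\label{S2.1}

We measure the failure of detailed balance by
\begin{equation}
j(\mu)=\sup\big\{|\mu(c_b\nabla_bF)|\colon\,b\text{ a bond},\ F\text{ local},\ |F|\leq1\big\},
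\end{equation}
where $\nabla_bF(\eta)=F(\eta^b)-F(\eta)$. We write $j(t)=j(\mu_t)$.

\begin{lemma}
\label{ldiss}
$\int_{t_1}^{t_2}j(t)^2\,dt\leq2[E(t_1)-E(t_2)]$ for all $0\leq t_1\leq t_2$.
\end{lemma}

\begin{proof}
Let $\mu^N_t$ be the law of the dynamics in the closed box $B_N$ with empty boundary condition, started from $\mu_0|_{B_N}$. Put $J_b(\eta)=\mu^N_t(\eta)c_b(\eta)$, which has total mass at most $1$. By reversibility of $\pi_N$ and Pinsker's inequality,
\begin{equation}
\label{prod}
-\frac{d}{dt}\KL(\mu^N_t\mid\pi_N)=\sum_{b,\eta}J_b(\eta)\log\frac{J_b(\eta)}{J_b(\eta^b)}
\geq\frac12\sum_b\Big(\sum_\eta|J_b(\eta)-J_b(\eta^b)|\Big)^2.
\end{equation}
Run the finite and the infinite dynamics with the same Poisson clocks. The rates are bounded and have finite range. Hence the probability of a discrepancy at $x$ before time $t_2$ tends to zero as the distance from $x$ to the boundary tends to infinity, uniformly in $N$.

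This has two consequences. First, the expected number of discrepancies is $o(N^d)$. The energies therefore differ by $o(N^d)$, and by Fano's inequality so do the entropies. Thus $N^{-d}\KL(\mu^N_t\mid\pi_N)\to E(t)$. Second, for any bond $b$ and any local $F$ with $|F|\leq1$, the inner sum on the right of \eqref{prod} is at least $|\mu_t(c_b\nabla_bF)|-o(1)$ for $N^d-o(N^d)$ translates of $b$. Hence the right-hand side divided by $N^d$ has lower limit at least $\frac12j(t)^2$. Integrate over $t$ and use Fatou's lemma.
\end{proof}

In particular, $E$ is non-increasing. Writing $(1+t)^p=1+\int_0^tp(1+u)^{p-1}du$ and using Fubini's theorem, we also get
\begin{equation}
\label{weighted}
\int_0^T(1+t)^pj(t)^2\,dt\leq2E(0)+2\int_0^T(1+t)^{p-1}E(t)\,dt,\qquad p\in(0,1).
\end{equation}

\begin{lemma}
\label{ltrans}
For all $r$ and $T$,
\[
\mu_T(|\bar\eta_r-\rho|)\leq\mu_0(|\bar\eta_r-\rho|)+\frac dr\int_0^Tj(t)\,dt.
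\]
\end{lemma}

\begin{proof}
Let $F=|\bar\eta_r-\rho|$. Then $\nabla_bF=0$ except on the $2dr^{d-1}$ bonds leaving $B_r$, where $|\nabla_bF|\leq r^{-d}$. Since $\nabla_b\nabla_bF=-2\nabla_bF$, we have $|\mu_t(c_b\nabla_bF)|\leq\frac12r^{-d}j(t)$. Now use $\frac d{dt}\mu_t(F)=\sum_b\mu_t(c_b\nabla_bF)$.
\end{proof}

\subsection{Measuring the chemical potential}
\label{S2.2}

In this section we consider Model I. We show that if $j(\mu)$ is small, then $\mu$ nearly satisfies detailed balance for creation and annihilation of particles, with a chemical potential that can be read off from the configuration far away. Fix $A$ such that $A^{-1}\leq a_x\leq A$.

Let $W$ be a finite box containing all sites under consideration in its interior, and let $H_W$ be the energy in $W$. For $\eta\in\{0,1\}^W$ put
\[
f(\eta)=\mu|_W(\eta)\,e^{\beta H_W(\eta)},\qquad
D_{xy}(\eta)=e^{-\beta H_W(\eta)}\,|f(\eta^{xy})-f(\eta)|.
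\]
We view $D_{xy}$ as a measure, with total mass $\|D_{xy}\|$.

\begin{lemma}
\label{lmove}
$\|D_{xy}\|\leq C|x-y|\,j(\mu)$.
\end{lemma}

\begin{proof}
For a bond $b$ we have $\sum_\eta c_b(\eta)D_b(\eta)\leq j(\mu)$, and $c_b(\eta)\geq c$ when $\eta^b\neq\eta$. This settles the case of neighbors. An exchange at $\ell^1$-distance $2$ or $3$ is a product of at most five exchanges of neighbors, each of which changes the energy by a bounded amount. This settles those distances as well.

In general, select sites $x=x_0,\dots,x_m=y$ along a shortest lattice path, with consecutive $\ell^1$-distances $2$ or $3$. Freeze all other sites. The selected sites do not interact, so their weight is proportional to $\prod_i\hat a_i^{\,\eta_{x_i}}$ with constants $\hat a_i\in[A^{-1},A]$. At the cost of a bounded factor, replace $\hat a_0$ and $\hat a_m$ by $A$. For $i<k$ put
\[
M_{ik}=\sum_\xi\Big(\prod_{l\neq i,k}\hat a_l^{\,\xi_l}\Big)\,|f(\xi,1_i,0_k)-f(\xi,0_i,1_k)|,
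\]
where $\xi$ runs over the values at the other selected sites. It suffices to show that $M_{0m}\leq\sum_iM_{i,i+1}$.

Let $i<l<k$ with $\hat a_l\leq\min(\hat a_i,\hat a_k)$. On these three sites, carry out the exchange as $100\to010\to001$ or as $110\to101\to011$. In the second route each move has a spectator particle at $i$ or $k$, whose weight is at least $\hat a_l$. The four moves are distinct, and so $M_{ik}\leq M_{il}+M_{lk}$. Apply this with $l$ a maximizer of $\hat a$ strictly between $i$ and $k$. The property that both endpoints dominate the interior holds for $[0,m]$ and passes to both subintervals. The claim follows by induction.
\end{proof}

Put $u_x=\eta_x+q_x\in[A^{-1},A]$. A \emph{probe} is a finite non-empty set $Y$ of pairwise non-adjacent sites. Its \emph{reading} is
\begin{equation}
\lambda_Y=\frac{\sum_{y\in Y}g_y}{\sum_{y\in Y}u_y}\in[-1,1].
\end{equation}
A flip $\eta_y\to1-\eta_y$ at a site $y\in Y$ changes $\lambda_Y$ by at most $C/|Y|$. The ratio $\zeta=(1+\lambda_Y)/(1-\lambda_Y)$ estimates the factor by which the activity exceeds its equilibrium value.

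\begin{lemma}
\label{lwidom}
Let $Y$ be a probe with $n$ sites, and let $x$ be neither in $Y$ nor adjacent to $Y$. Let $\cA$ be a cylinder event that is invariant under the flips at the sites of $Y\cup\{x\}$. Let $F$ be a local function with $|F|\leq1$ that changes by at most $L/n$ under each of these flips, where $L\geq1$. Then
\begin{equation}
\label{widom}
\big|\mu\big(1_\cA F\,(g_x-u_x\lambda_Y)\big)\big|\leq\frac{CL}n\,\mu(\cA)+\frac Cn\sum_{y\in Y}D_{xy}(\cA).
\end{equation}
If $Y$ is within distance $R$ of $x$, then the right-hand side is at most $C[L/n+Rj(\mu)]$.
\end{lemma}

\begin{proof}
Let $G=2nF/\sum_{y\in Y}u_y$. This function is bounded by $C$ and changes by at most $CL/n$ under each flip. We have
\[
F\,(g_x-u_x\lambda_Y)=\frac1n\sum_{y\in Y}G\,(\eta_xq_y-q_x\eta_y).
\]
Fix $y$, and pair each $\eta\in\cA$ for which $(\eta_x,\eta_y)=(1,0)$ with $\eta^{xy}\in\cA$. The pair contributes
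\[
\mu|_W(\eta)\,a_y\,G(\eta)-\mu|_W(\eta^{xy})\,a_x\,G(\eta^{xy}).
\]
Since $e^{-\beta H_W(\eta)}a_y=e^{-\beta H_W(\eta^{xy})}a_x$, this is at most $CD_{xy}(\eta)+C(L/n)\mu|_W(\eta^{xy})$ in absolute value. Summation gives \eqref{widom}. The last claim follows from Lemma~\ref{lmove}.
\end{proof}

\begin{lemma}
\label{lprobe}
Let $Y$ be a probe with $n$ sites and diameter at most $R$, where $R\geq1$.\\
(a) $\mu(\lambda_Y^2)\leq C[s(\mu)+1/n+Rj(\mu)]$.\\
(b) Let $Y'$ be a translate of $Y$ at distance between $2$ and $R$ from $Y$, and let $x\notin Y\cup Y'$. Then
\[
\big|\mu\big((\eta_x-\rho)(\lambda_Y-\lambda_{Y'})\big)\big|\leq C[1/n+Rj(\mu)].
\]
\end{lemma}

\begin{proof}
(a) Pick $x$ and $x'=x+2e_1$ at distance between $2$ and $4$ from $Y$. Apply Lemma~\ref{lwidom} at $x$ with $F=g_{x'}/A$, and then at $x'$ with $F=u_x\lambda_Y/A$. Up to an error $C[1/n+Rj(\mu)]$, this turns $\mu(g_xg_{x'})$ into $\mu(u_xu_{x'}\lambda_Y^2)\geq A^{-2}\mu(\lambda_Y^2)$.

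(b) Apply Lemma~\ref{lwidom} at a site $y\in Y$, with probe $Y'$ and $F=n(\eta_x-\rho)/(A\sum_{z\in Y}u_z)$, and average over $y$.
\end{proof}

\subsection{Proof of Theorem~\ref{tLS}}
\label{S2.3}

By the ergodic theorem there is an $r_1\geq r_0$ such that $\mu_0(|\bar\eta_r-\rho|)\leq\delta/2$ for all $r\geq r_1$. Hypothesis (H) and Lemma~\ref{ltrans} give
\begin{equation}
\label{master}
\frac\sigma{E(T)}\leq\ell(T)\leq r_1+1+\frac{2d}\delta\int_0^Tj(t)\,dt.
\end{equation}
Since $j$ is square integrable by Lemma~\ref{ldiss}, the integral is $o(T^{1/2})$. This proves (b).

By the Cauchy--Schwarz inequality and \eqref{weighted} with $p=\frac34$,
\begin{equation}
\label{CS}
\Big(\int_0^Tj(t)\,dt\Big)^2\leq8(1+T)^{1/4}\Big[E(0)+\int_0^T(1+t)^{-1/4}E(t)\,dt\Big].
\end{equation}
If $E(t)=O(t^{-1/3})$, then the right-hand side is $O(T^{2/3})$, and (c) follows from \eqref{master}.

For (a), put $I_T=\int_0^TE(t)^2dt$ and let $T\geq1$. The last integral in \eqref{CS} is at most $2I_T^{1/2}T^{1/4}$. Hence
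\[
\ell(T)^2\leq C_0T^{1/4}+C_1(TI_T)^{1/2},
\]
where $C_0$ depends on $\mu_0$, while $C_1$ depends only on $d$ and $\delta$. Since $E$ is non-increasing, $I_T\geq TE(T)^2\geq\sigma^2T/\ell(T)^2$. Therefore
\[
\sigma^2T\leq C_0T^{1/4}I_T+C_1T^{1/2}I_T^{3/2}.
\]
It follows that $I_T\geq\sigma^2T^{3/4}/(2C_0)$ or $I_T\geq(\sigma^2/(2C_1))^{2/3}T^{1/3}$, which proves \eqref{LSbound}. \qed

\subsection{Proof of Theorem~\ref{tH}}
\label{S2.4}

\subsubsection{Model I}

In the variables $2\eta_x-1$, the measure $\pi_N$ is the Ising measure with minus boundary condition. We use its random-cluster representation. Let $m^*=\rho_+-\rho_-$ be the spontaneous magnetization. We need the following result.
\begin{itemize}
\item[] For $\beta>\beta_c$ and small $\varepsilon>0$ there are $l,c>0$ such that, for large $r$ and every random-cluster boundary condition on $B_r$, the following holds with probability at least $1-e^{-cr^{d-1}}$. The largest cluster in $B_r$ has density within $\varepsilon$ of $m^*$, and the other clusters of diameter larger than $l$ have total density at most $\varepsilon$.
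\end{itemize}
For $d=2$ this is due to Couronn\'e and Messikh~\cite{CM}. For $d\geq3$ it is due to Pisztora~\cite[Theorem 1.2]{Pi}, in combination with Bodineau's theorems that the slab threshold equals $\beta_c$ \cite{Bo05} and that the free and wired measures coincide \cite{Bo06}.

Let $8\delta=\min(\rho-\rho_-,\rho_+-\rho)$ and take $\varepsilon\leq\delta$. Divide $B_N$, with $N=Mr$, into $M^d$ blocks of side $r$. Call a block \emph{mixed} when its density is within $4\delta$ of $\rho$. Its magnetization per site is then at most $m^*-8\delta$ in absolute value.

Given the bonds, the clusters of diameter at most $l$ in the interior of a block receive independent symmetric signs. By Hoeffding's inequality, their total spin exceeds $\delta r^d$ in absolute value with probability at most $2e^{-cr^d}$, independently for different blocks. If this does not happen and the cluster event above occurs, then for large $r$ the magnetization per site is at least $m^*-4\delta$ in absolute value, and the block is not mixed. The cluster estimate is uniform in the boundary condition, so any $k$ given blocks are all mixed with probability at most $(e^{-cr^{d-1}}+2e^{-cr^d})^k$. Let $\cA$ be the event that at least half of the blocks are mixed. Summing over at most $2^{M^d}$ sets of blocks, we find $\sigma>0$ and $r_0$ such that
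\[
\pi_N(\cA)\leq\exp[-2\sigma r^{d-1}M^d],\qquad r\geq r_0.
\]

Suppose that $\mu(|\bar\eta_r-\rho|)\leq\delta$. Then each block is mixed with $\mu$-probability at least $\frac34$, and so $\mu(\cA)\geq\frac12$. The entropy inequality gives
\[
\KL(\mu|_{B_N}\mid\pi_N)\geq\mu(\cA)\log\frac1{\pi_N(\cA)}-\log2\geq\frac\sigma rN^d-\log2.
\]
Let $M\to\infty$ to get (H). \qed

\subsubsection{Model II}

We first show that, for $\beta$ large,
\begin{equation}
\label{peierls}
w_k(\mu)\leq E(\mu)+e^{-k}\qquad\text{for all $\mu$ and all $k\geq1$}.
\end{equation}
Call a dual vertex \emph{bad} when the $2^d$ sites around it are neither all vacant nor a checkerboard. Let $\pi_N^{\rm per}$ be the Gibbs measure on the torus of even side $N$. It is reflection positive through planes of sites, because the interaction is nearest-neighbor. If all vertices are bad, then at least $2^{1-d}N^d$ bonds are of type $0i$ or $ii$. By \eqref{bonds}, and because the partition sum is at least $1$, this has probability at most $\varepsilon^{N^d}$, where $\varepsilon\to0$ as $\beta\to\infty$. By the chessboard estimate \cite{Bi}, any $i$ given vertices are all bad with probability at most $\varepsilon^i$.

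Let $X$ be the number of vertices in $\ell^\infty$-connected components of bad vertices of size larger than $k/d$. Summing over the possible families of such components, we get, for $\varepsilon$ small and with $C_d$ depending only on $d$,
\[
\pi_N^{\rm per}(e^X)\leq\exp\Big[N^d\sum_{i>k/d}(C_d\,\varepsilon)^i\Big]\leq\exp[N^de^{-k}].
\]
A contour with more than $k$ faces has more than $k/d$ vertices, all of them bad. Hence $\mu(X)\geq N^dw_k(\mu)-o(N^d)$. The entropy inequality $\mu(X)\leq\KL(\mu|_{B_N}\mid\pi_N^{\rm per})+\log\pi_N^{\rm per}(e^X)$ now gives \eqref{peierls}.

Suppose that (H) fails. Then there are $r_n\to\infty$ and $\mu_n$ such that $r_nE(\mu_n)\to0$ and $\mu_n(|\bar\eta_{r_n}-\rho|)\to0$. Along a subsequence, $\mu_n$ converges to a measure $\bar\mu$ with density $\rho$ and $E(\bar\mu)=0$. Thus $\bar\mu=(1-p)\nu_-+p\nu_+$ with $p\in(0,1)$.

Let $o_x=1_{\{\eta_x\neq0\}}$, and erase the contours with at most $k$ faces by defining the local function
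\[
\chi_k(x)=o_x+\sum_{\gamma\in\eta,\,|\gamma|\leq k}1_{\{x\in S(\gamma)\}}\pmod 2.
\]
The field $\chi_k$ changes only across contours with more than $k$ faces. Moreover, $\chi_i(x)\neq\chi_{i-1}(x)$ requires a contour with $i$ faces within distance $i$ of $x$. With $k_n=\lceil2\log r_n\rceil\geq k$, it follows for $y\in B_{r_n}$ that
\[
\mu_n\big(\chi_k(0)\neq\chi_k(y)\big)\leq d\,r_nw_{k_n}(\mu_n)+2\sum_{i=k+1}^{k_n}(2i+2)^dw_{i-1}(\mu_n).
\]
By \eqref{peierls}, the upper limit $\varepsilon_k$ of the right-hand side as $n\to\infty$ tends to zero as $k\to\infty$.

The average of $\mu_n(\chi_k(0)(o_y-\rho))$ over $y\in B_{r_n}$ tends to zero. Replacing $\chi_k(0)$ by $\chi_k(y)$ and using translation invariance, we get $|\bar\mu(\chi_k(0)(o_0-\rho))|\leq\varepsilon_k$. As $k\to\infty$, $\chi_k(0)$ tends to $0$ under $\nu_-$ and to $1$ under $\nu_+$. Hence $p(\rho_+-\rho)=0$, which is a contradiction. \qed

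\subsection{Proof of Theorem~\ref{tconv}}
\label{S2.5}

We prove the following static estimate in Steps 1--3, and apply it to the dynamics in Step 4.

\begin{proposition}
\label{pHWI}
For Model I, for all $\mu$ and all integers $R\geq2$,
\[
E(\mu)\leq C\big[(\log R)^{-1/d}+\mu(|\bar\eta_R-\rho|)+Rj(\mu)\big].
\]
\end{proposition}

\subsubsection{Step 1: Local equilibrium}

Since $E$ is bounded, we may assume that $R$ is large. Let $R_1\geq8r$ be integers, to be chosen below. Let $Y$ be the probe of sites with even coordinates in $[2R_1,3R_1]^d$, so that $|Y|\geq R_1$. Write $\lambda=\lambda_Y$ and $\zeta=(1+\lambda)/(1-\lambda)\in[0,\infty]$.

For $x\in B_r$, let $\Pi_x$ be the operator that resamples $\eta_x$ according to the Gibbs weights with the activity multiplied by $\zeta$. Let $\Pi$ be the operator that resamples all of $B_r$ in this way. If $F^1$ and $F^0$ denote $F$ with $\eta_x$ set to $1$ and $0$, then
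\begin{equation}
\label{heat}
F-\Pi_xF=\frac{F^1-F^0}{1-\lambda+a_x(1+\lambda)}\,(g_x-u_x\lambda).
\end{equation}
One sweep of the updates $\Pi_x$ through $B_r$ produces the full box (if $\lambda\geq0$) or the empty box (if $\lambda<0$) with probability at least $e^{-Cr^d}$, from any starting point. By Doeblin's argument, a product of $m=\lceil e^{Cr^d}\rceil$ single-site updates is therefore within $1/r$ of $\Pi$, uniformly on functions bounded by $1$.

Let $F$ be local with $|F|\leq1$. Suppose that $F$ depends on the sites of $Y$ only through $\lambda$, and is $1$-Lipschitz in $\lambda$. Each update raises the Lipschitz constant by at most $C$. Applying \eqref{heat} and Lemma~\ref{lwidom} $m$ times, we get $|\mu(F-\Pi F)|\leq1/r+Cm^2[1/R_1+R_1j(\mu)]$. Choose $R_1=8rm^2$, and choose $r$ maximal such that $R_1^2\leq R$. Then $r\geq c(\log R)^{1/d}$ and
\begin{equation}
\label{loceq}
|\mu(F-\Pi F)|\leq C\varepsilon,\qquad\varepsilon=1/r+Rj(\mu).
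\end{equation}

\subsubsection{Step 2: Free energy of a block}

Let $\cG$ be generated by the sites outside $B_r\cup Y$. Tile $\Z^d$ with translates of $B_r$. The specific entropy of $\mu$ times $r^d$ is the entropy of $B_r$ given the lexicographically earlier tiles. These tiles do not meet $Y$, so this is at least the entropy of $B_r$ given $\cG$. Hence
\[
r^dE(\mu)\leq\mu\big(\KL(\mu(\cdot\mid\cG)|_{B_r}\mid\pi_r)\big)+Cr^{d-1}.
\]
View $\Pi$ as a random probability measure on $\{0,1\}^{B_r}$. By \eqref{loceq} and approximation by local functions, the expected total variation distance between $\mu(\cdot\mid\cG)|_{B_r}$ and $\mu(\Pi\mid\cG)$ is at most $C\varepsilon$. Fano's inequality and the convexity of relative entropy give
\begin{equation}
\label{Eblock}
E(\mu)\leq\mu(\mathsf k)+C\varepsilon,\qquad\mathsf k=r^{-d}\,\KL(\Pi\mid\pi_r)\in[0,C].
\end{equation}

Changing the boundary condition changes probabilities in $B_r$ by a factor at most $e^{Cr^{d-1}}$. Therefore, for $0<\zeta<\infty$,
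\[
\mathsf k\leq(\log\zeta)\,\Pi\bar\eta_r-r^{-d}\log\nu_\rho\big(\zeta^{r^d\bar\eta_r}\big)+C/r
\leq(\log\zeta)(\Pi\bar\eta_r-\rho)+C/r,
\]
where the last step is Jensen's inequality. Fix $h$ so large that $\Pi\bar\eta_r\geq(1+\rho)/2$ when $\log\zeta>h$, and $\Pi\bar\eta_r\leq\rho/2$ when $\log\zeta<-h$. For $|\log\zeta|\leq h$ the ratio $\lambda/\log\zeta$ lies in $[c,\frac12]$. For $|\log\zeta|>h$ we have $\lambda(\Pi\bar\eta_r-\rho)\geq c$. In both cases $\lambda(\Pi\bar\eta_r-\rho)\geq c\,\mathsf k-C/r$. Combining this with \eqref{Eblock}, and with \eqref{loceq} for $F=\lambda(\bar\eta_r-\rho)$, we obtain
\begin{equation}
\label{Ecov}
E(\mu)\leq C\mu\big(\lambda(\bar\eta_r-\rho)\big)+C\varepsilon.
\end{equation}

\subsubsection{Step 3: From the small block to the large block}

For $x\in B_r$ and $x'\in B_R$, translation invariance gives
\[
\mu\big(\lambda_Y(\eta_{x'}-\rho)\big)=\mu\big(\lambda_{Y+x-x'}(\eta_x-\rho)\big).
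\]
If $|x-x'|\geq5R_1$, then by Lemma~\ref{lprobe}(b) this is within $C\varepsilon$ of $\mu(\lambda_Y(\eta_x-\rho))$. The remaining $x'$ form a fraction at most $CR_1/R\leq C/r$ of $B_R$. Averaging over $x$ and $x'$, we get $\mu(\lambda(\bar\eta_r-\rho))\leq\mu(|\bar\eta_R-\rho|)+C\varepsilon$. Together with \eqref{Ecov}, this proves Proposition~\ref{pHWI}.

\subsubsection{Step 4: Choice of a good time}

Let $T$ be large and put $E_*=E(T^{1/4})$. By Lemma~\ref{ldiss} there is a $t\in[T^{1/2},T]$ with $tj(t)^2\leq8E_*/\log T$, and moreover $\int_0^tj(u)\,du\leq CT^{1/8}+(2tE_*)^{1/2}$. Apply Proposition~\ref{pHWI} and Lemma~\ref{ltrans} at time $t$ with $R=\lceil t^{1/2}(\log T)^{1/4}\rceil$. Since $E(T)\leq E(t)$, this gives
\[
E(T)\leq C\Big[(\log T)^{-1/d}+\sup_{R\geq T^{1/4}}\mu_0(|\bar\eta_R-\rho|)+E_*^{1/2}(\log T)^{-1/4}\Big].
\]
Hence $E(T)\to0$. By lower semicontinuity, every limit point of $\mu_t$ is a translation-invariant Gibbs measure. It has density $\rho$, and so it equals $\nu_\rho$.

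If $\mu_0$ is a product measure, then the supremum is at most $T^{-1/4}$. Since $d\geq2$, the locally bounded function $X(T)=(\log T)^{1/d}E(T)$ then satisfies $X(T)\leq C+CX(T^{1/4})^{1/2}$. It is therefore bounded. \qed

\subsection{Proof of Theorem~\ref{twalls}}
\label{S2.6}

Here $\Delta=dU$, so the energy of a finite configuration is $U/2$ times its number of faces. Under $\pi_N$ the contours form a gas with weights $z_\gamma=e^{-\tau|\gamma|}$, $\tau=\beta U/2$, subject only to the condition that their vertex sets are disjoint. Choose $\kappa=\kappa(d)\geq2$ such that at most $\kappa^k$ contours with $k$ faces contain a given vertex $v$. We take $\tau$ so large that
\begin{equation}
\label{small}
\sum_{\gamma\ni v}z_\gamma^{1/2}\,8^{|V(\gamma)|}\,|\gamma|^4\leq\tfrac12.
\end{equation}
Given $K$, call $\gamma$ \emph{small} when $|\gamma|\leq K$, and \emph{large} otherwise. By \eqref{small}, the large contours through $v$ have total weight at most $e^{-\tau K/2}$.

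We prove the following static estimate in Steps 1--4, and apply it to the dynamics in Step 5.

\begin{proposition}
\label{pwalls}
For all $\mu$ and all integers $K\geq2$ and $R\geq K^2$ we have $E(\mu)\leq CK\varepsilon$, where
\[
\varepsilon=K^4\big[w_K(\mu)+s(\mu)\big]+\kappa^KK^4\big[R^{-d}+Rj(\mu)\big]+e^{-\tau K/2}.
\]
\end{proposition}

\subsubsection{Step 1: Revealing the contours one at a time}

Let $N$ be large, and declare all sites outside $B_N$ vacant. Order the dual vertices of $B_N$ lexicographically. At vertex $v$, reveal the contour whose first vertex is $v$, or the symbol $\emptyset$ if there is none. Let $\cF_v$ be generated by what was revealed before $v$. Let $\mathsf q_v$ and $\mathsf p_v$ be the conditional laws, given $\cF_v$, of what is revealed at $v$ under $\mu$ and $\pi_N$, respectively. The chain rule reads
\begin{equation}
\label{chain}
\KL(\mu|_{B_N}\mid\pi_N)=\sum_v\mu\Big(\sum_\gamma\varphi\big(\mathsf q_v(\gamma),\mathsf p_v(\gamma)\big)\Big),
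\qquad\varphi(q,p)=q\log\frac qp-q+p,
\end{equation}
where the inner sum includes $\emptyset$.

Let $\cD_v$ be the set of vertices $\geq v$ that are not on a contour revealed before $v$. Given $\cF_v$, the remaining contours form under $\pi_N$ the contour gas in $\cD_v$. For a set $X$ of vertices, let $[X]$ be the indicator that no contour meets $X$. Conditioning on one vertex at a time and using \eqref{small}, we get $\pi_N([X]\mid\cF_v)\geq2^{-|X|}$ for $X\subset\cD_v$. Hence
\begin{equation}
\label{plower}
\mathsf p_v(\gamma)=z_\gamma\,\pi_N([V(\gamma)]\mid\cF_v)\in\big[2^{-|V(\gamma)|}z_\gamma,\,z_\gamma\big],
\qquad v\in V(\gamma)\subset\cD_v,
\end{equation}
and so $\varphi(\mathsf q_v(\gamma),\mathsf p_v(\gamma))\leq C|\gamma|\,\mathsf q_v(\gamma)+z_\gamma$.

It follows that the large contours contribute at most $CN^d[w_K(\mu)+e^{-\tau K/2}]+o(N^d)$ to \eqref{chain}. The other terms contribute at most $CK$ for each $v$, so vertices within distance $5R$ of the boundary can be ignored. Vertices with $v\notin\cD_v$ contribute nothing. It remains to show that, for fixed $v$ away from the boundary, the small contours and $\emptyset$ contribute at most $CK\varepsilon$. From now on we drop the index $v$.

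\subsubsection{Step 2: Erasing a small contour}

Let $Y_0$ be the probe of sites with even coordinates in $v+[2R,3R]^d$, and let $n=|Y_0|\geq cR^d$. Let $Y$ be the $\cF$-measurable set of sites in $Y_0$ whose $2^d$ surrounding vertices all lie in $\cD$. A revealed contour that reaches $Y_0$ is large, so $\mu(|Y_0\setminus Y|)\leq2^dw_K(\mu)\,n$. If $|Y|\geq n/2$, then put
\[
\lambda=\lambda_Y,\qquad\theta=(1-K^4\lambda^2)_+,
\]
and note that $|\lambda-\lambda_{Y_0}|\leq C|Y_0\setminus Y|/n$. Otherwise put $\lambda=\theta=0$. Write $\zeta=(1+\lambda)/(1-\lambda)$ and $\Theta=\mu(|\lambda|\mid\cF)$. By Lemma~\ref{lprobe}(a),
\begin{equation}
\label{theta}
\mu(\Theta^2)\leq C\varepsilon,\qquad\mu(1-\theta)\leq C\varepsilon.
\end{equation}

Let $\gamma$ be small and let $X$ be a set of vertices disjoint from $V(\gamma)$, both within distance $R$ of $v$. When $X\cup V(\gamma)\subset\cD$, put
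\[
\mathrm{err}(\gamma,X)=\mu\big(1_{\{\gamma\in\eta\}}[X]-z_\gamma[X\cup V(\gamma)]\,\big|\,\cF\big),
\]
and otherwise put $\mathrm{err}(\gamma,X)=0$. Under $\pi_N$ this quantity would vanish.

\begin{lemma}
\label{lerase}
$|\mathrm{err}(\gamma,X)|\leq Cz_\gamma|\gamma|^2\Theta+\mathsf r(\gamma,X)$, where $\mathsf r\geq0$ and, for every vertex $v'$ and every $X$,
\[
\sum_{\gamma\ni v'}\mu\big(\mathsf r(\gamma,X)\big)\leq C\varepsilon,
\]
the sum running over the contours $\gamma$ just described.
\end{lemma}

\begin{proof}
Fix an atom $\cA$ of $\cF$ on which $X\cup V(\gamma)\subset\cD$. List $S=S(\gamma)$ lexicographically as $x_1,\dots,x_k$, so that $k\leq K^2$, and put $S_i=\{x_1,\dots,x_i\}$.

The atom $\cA$ is invariant under the flip at any site whose surrounding vertices lie in $\cD$. This includes the sites of $Y$. It also includes the sites of $S$. Indeed, the union of the closed unit cubes around them lies in the convex hull of $\gamma$, so its vertices are $\geq v$. A revealed contour is connected, starts outside this union and does not meet its boundary $\gamma$, so it stays outside.

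Let $\eta^{S_i}$ be $\eta$ flipped on $S_i$, and let $m_i$ be the number of particles in $\eta^{S_i}$ minus that in $\eta$. Put $F_0=1_{\{\gamma\in\eta\}}[X]$ and, where $\theta>0$,
\[
F_i(\eta)=F_0(\eta^{S_i})\,e^{-\beta[H(\eta^{S_i})-H(\eta)]}\,\zeta^{m_i},\qquad i=1,\dots,k.
\]
Then $F_k=z_\gamma[X\cup V(\gamma)]\,\zeta^{m_k}$.

We claim that $F_i\leq C$. Since $|\lambda|\leq K^{-2}$ and $|m_i|\leq K^2$, we have $\zeta^{m_i}\leq C$. Next suppose that $\gamma\in\eta^{S_i}$. We obtain $\eta$ from $\eta^{S_i}$ by flipping $S$, which removes $|\gamma|$ faces, and then flipping $S\setminus S_i$. On every axis-parallel line, $S\setminus S_i$ is the intersection of $S$ with a half-line, and so it has no more intervals than $S$. The second flip therefore adds at most $|\gamma|$ faces. Hence $H(\eta)\leq H(\eta^{S_i})$, which proves the claim.

Let $x=x_i$, and let $F^1$ and $F^0$ be $F_{i-1}$ with $\eta_x$ set to $1$ and $0$. Then $F_i=\eta_xF^0/(a_x\zeta)+q_x\zeta F^1$, and therefore
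\[
\theta\,(F_{i-1}-F_i)=\frac\theta{1-\lambda}\Big(F^1-\frac{F^0}{a_x\zeta}\Big)\,(g_x-u_x\lambda).
\]
The factor in front of $g_x-u_x\lambda$ is bounded by $C$ and does not depend on $\eta_x$. It depends on the sites of $Y$ only through $\lambda$, with Lipschitz constant $CK^2$. Apply \eqref{widom} on each atom with $|Y|\geq n/2$, sum over the atoms and over $i$, and use Lemma~\ref{lmove}. This gives
\begin{equation}
\label{tele}
\mu\big(|\mu(\theta(F_0-F_k)\mid\cF)|\,1_{\{X\cup V(\gamma)\subset\cD\}}\big)\leq CK^4[R^{-d}+Rj(\mu)].
\end{equation}

Finally, split the integrand in $\mathrm{err}(\gamma,X)$ as
\[
z_\gamma\,\theta\,[X\cup V(\gamma)]\,(\zeta^{m_k}-1)+\theta(F_0-F_k)+(1-\theta)\big(F_0-z_\gamma[X\cup V(\gamma)]\big).
\]
The first term is at most $Cz_\gamma|\gamma|^2|\lambda|$ in absolute value. Let $\mathsf r(\gamma,X)$ be the absolute value of the conditional expectation of the other two when $X\cup V(\gamma)\subset\cD$, and zero otherwise. For the second term use \eqref{tele} and the fact that at most $2\kappa^K$ small contours contain $v'$. For the third use \eqref{theta} and $\sum_{\gamma\ni v'}(1_{\{\gamma\in\eta\}}+z_\gamma)\leq2$.
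\end{proof}

\subsubsection{Step 3: Approximate Kirkwood--Salsburg equations}

Put $\Xi(X)=\mu([X]\mid\cF)-\pi_N([X]\mid\cF)$ when $X\subset\cD$, and $\Xi(X)=0$ otherwise.

\begin{lemma}
\label{lKS}
$\mu(\Xi(X)^2)\leq C\,4^{|X|}\varepsilon$ for all $X$ within distance $K$ of $v$.
\end{lemma}

\begin{proof}
We have $\Xi(\emptyset)=0$. Let $X\neq\emptyset$ be within distance $r\leq R-K$ of $v$. Pick $v'\in X$ and put $X'=X\setminus\{v'\}$. When $X\subset\cD$,
\[
[X]=[X']-\sum_{\gamma\ni v',\ V(\gamma)\subset\cD\setminus X'}1_{\{\gamma\in\eta\}}[X'].
\]
Take conditional expectations under $\mu$ and $\pi_N$, and subtract. On $\{X\subset\cD\}$ this gives
\begin{equation}
\label{KS}
\Xi(X)=\Xi(X')-\sum_{\substack{\gamma\ni v'\text{ small}\\V(\gamma)\cap X'=\emptyset}}z_\gamma\,\Xi(X'\cup V(\gamma))+Z.
\end{equation}
Here $Z$ collects the terms $\mathrm{err}(\gamma,X')$ and the large contours, and we set $Z=0$ off $\{X\subset\cD\}$. The large contours contribute at most $w_K(\mu)+e^{-\tau K/2}$ in mean. By Lemma~\ref{lerase}, we therefore have $|Z|\leq C\Theta+Z'$ with $Z'\geq0$ and $\mu(Z')\leq C\varepsilon$. Also $|Z|\leq3$, by \eqref{KS} and $|\Xi|\leq1$. Hence $Z^2\leq C\Theta^2+6Z'$, and $\mu(Z^2)\leq C\varepsilon$ by \eqref{theta}.

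Let $M(r)\leq1$ be the maximum of $2^{-|X|}\mu(\Xi(X)^2)^{1/2}$ over the sets $X$ within distance $r$ of $v$. By \eqref{KS} and \eqref{small},
\[
M(r)\leq\tfrac34M(r+K)+C\varepsilon^{1/2},\qquad r\leq R-K.
\]
Iteration gives $M(K)\leq C\varepsilon^{1/2}+(\frac34)^{R/K-2}$. Since $R/K\geq R^{1/2}$, the last term is at most $CR^{-d/2}\leq C\varepsilon^{1/2}$.
\end{proof}

\subsubsection{Step 4: Summing the relative entropy}

For $q\in[0,1]$ and $p\in(0,1]$ we have both $\varphi(q,p)\leq(q-p)^2/p$ and $\varphi(q,p)\leq|q-p|\log(e/p)$. Consequently, for $h,h'\geq0$,
\begin{equation}
\label{huber}
|q-p|\leq h+h'\quad\Longrightarrow\quad\varphi(q,p)\leq4h^2/p+2h'\log(e/p).
\end{equation}
Since $\mathsf q(\emptyset)-\mathsf p(\emptyset)=\Xi(\{v\})$ and $\mathsf p(\emptyset)\geq\frac12$, the symbol $\emptyset$ contributes at most $C\varepsilon$ to the term of $v$ in \eqref{chain}. For a small contour $\gamma\ni v$ in $\cD$,
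\[
\mathsf q(\gamma)-\mathsf p(\gamma)=z_\gamma\,\Xi(V(\gamma))+\mathrm{err}(\gamma,\emptyset).
\]
Apply \eqref{huber} with $h=z_\gamma(|\Xi(V(\gamma))|+C|\gamma|^2\Theta)$ and $h'=\mathsf r(\gamma,\emptyset)$. By \eqref{plower}, \eqref{theta} and Lemmas~\ref{lerase}--\ref{lKS}, the small contours contribute at most
\[
C\varepsilon\sum_{\gamma\ni v}z_\gamma\,2^{|V(\gamma)|}\big(4^{|V(\gamma)|}+|\gamma|^4\big)+CK\varepsilon\leq CK\varepsilon.
\]
Divide \eqref{chain} by $N^d$ and let $N\to\infty$. This proves Proposition~\ref{pwalls}.

\subsubsection{Step 5: Integration over time}

Let $\alpha=1/(100\log\kappa)$. Choose $\tau_0$ such that $\beta U\geq\tau_0$ implies $\beta>\beta_c$, \eqref{small} and $\tau\alpha\geq2$. For $t$ large, apply Proposition~\ref{pwalls} to $\mu_t$ with $K=\lceil\alpha\log t\rceil$ and $R=\lceil t^{1/5}\rceil$. Then $\kappa^KK^5\leq Ct^{1/50}$, $R^{-d}\leq t^{-2/5}$ and $e^{-\tau K/2}\leq1/t$, so that
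\[
E(t)\leq C(\log t)^5[w(t)+s(t)]+Ct^{-19/50}+Ct^{11/50}j(t).
\]
Square and integrate. For the last term use \eqref{weighted} with $p=\frac{11}{25}$, and note that $(1+t)^{p-1}$ is square integrable. With $I_T=\int_0^TE(t)^2dt$ we obtain
\[
I_T\leq C(\log T)^{10}\int_2^T[w(t)+s(t)]^2\,dt+CT^{6/25}+CI_T^{1/2}.
\]
By Theorems~\ref{tLS}(a) and \ref{tH}(a), $I_T\geq cT^{1/3}$. The last two terms are therefore $o(I_T)$, and \eqref{wallbound} follows.

The Peierls estimate gives $w_K(\nu_\pm)\leq e^{-\tau K/2}\leq1/t$, and $s(\nu_\rho)=0$ was noted after Definition~\ref{defg}. Both $w_K$ and $s$ are determined by the marginal on a box of side $2K+6$, which is at most $\log t$ for large $t$. Hence
\[
w(t)+s(t)\leq C\|\mu_t-\nu_\rho\|_{B_{\lceil\log t\rceil}}+1/t.
\]
If \eqref{TV} failed, then the integral in \eqref{wallbound} would be $o(T^{1/3}/(\log T)^{10})$, which is a contradiction. \qed

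\begin{thebibliography}{99}

\bibitem{B1} S.\ Baldassarri, A.\ Gaudilli\`ere, F.\ den Hollander, F.R.\ Nardi, E.\ Olivieri and E.\ Scoppola, Droplet dynamics in a two-dimensional rarefied gas under Kawasaki dynamics, Stoch.\ Proc.\ Appl.\ 177 (2024), arXiv:2304.14099.

\bibitem{B2} S.\ Baldassarri, A.\ Gaudilli\`ere, F.\ den Hollander, F.R.\ Nardi, E.\ Olivieri and E.\ Scoppola, Homogeneous nucleation for two-dimensional Kawasaki dynamics, arXiv:2406.02099.

\bibitem{Bi} M.\ Biskup, Reflection positivity and phase transitions in lattice spin models, in: Lecture Notes in Math.\ 1970, Springer, 2009, 1--86.

\bibitem{Bo05} T.\ Bodineau, Slab percolation for the Ising model, Probab.\ Theory Relat.\ Fields 132 (2005) 83--118.

\bibitem{Bo06} T.\ Bodineau, Translation invariant Gibbs states for the Ising model, Probab.\ Theory Relat.\ Fields 135 (2006) 153--168.

\bibitem{BdHN} A.\ Bovier, F.\ den Hollander and F.R.\ Nardi, Sharp asymptotics for Kawasaki dynamics on a finite box with open boundary, Probab.\ Theory Relat.\ Fields 135 (2006) 265--310.

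\bibitem{BdHS} A.\ Bovier, F.\ den Hollander and C.\ Spitoni, Homogeneous nucleation for Glauber and Kawasaki dynamics in large volumes at low temperatures, Ann.\ Probab.\ 38 (2010) 661--713.

\bibitem{CCM} N.\ Cancrini, F.\ Cesi and F.\ Martinelli, The spectral gap for the Kawasaki dynamics at low temperature, J.\ Stat.\ Phys.\ 95 (1999) 215--271.

\bibitem{CNO} S.\ Conti, B.\ Niethammer and F.\ Otto, Coarsening rates in off-critical mixtures, SIAM J.\ Math.\ Anal.\ 37 (2006) 1732--1741.

\bibitem{CM} O.\ Couronn\'e and R.J.\ Messikh, Surface order large deviations for 2D FK-percolation and Potts models, Stoch.\ Proc.\ Appl.\ 113 (2004) 81--99.

\bibitem{DP} S.\ Dai and R.L.\ Pego, Universal bounds on coarsening rates for mean-field models of phase transitions, SIAM J.\ Math.\ Anal.\ 37 (2005) 347--371.

\bibitem{G79} H.-O.\ Georgii, \emph{Canonical Gibbs Measures}, Lecture Notes in Math.\ 760, Springer, 1979.

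\bibitem{G88} H.-O.\ Georgii, \emph{Gibbs Measures and Phase Transitions}, de Gruyter, 1988.

\bibitem{GL} B.\ Gois and C.\ Landim, Zero-temperature limit of the Kawasaki dynamics for the Ising lattice gas in a large two-dimensional torus, Ann.\ Probab.\ 43 (2015) 2151--2203.

\bibitem{GK} C.\ Gruber and H.\ Kunz, General properties of polymer systems, Commun.\ Math.\ Phys.\ 22 (1971) 133--161.

\bibitem{GPV} M.Z.\ Guo, G.C.\ Papanicolaou and S.R.S.\ Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions, Commun.\ Math.\ Phys.\ 118 (1988) 31--59.

\bibitem{dHNT} F.\ den Hollander, F.R.\ Nardi and A.\ Troiani, Metastability for Kawasaki dynamics at low temperature with two types of particles, arXiv:1101.6069.

\bibitem{dHOS} F.\ den Hollander, E.\ Olivieri and E.\ Scoppola, Metastability and nucleation for conservative dynamics, J.\ Math.\ Phys.\ 41 (2000) 1424--1498.

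\bibitem{Ho} R.\ Holley, Pressure and Helmholtz free energy in a dynamic model of a lattice gas, in: Proc.\ Sixth Berkeley Symp.\ Math.\ Statist.\ Probab., Vol.\ III, 1972, 565--578.

\bibitem{Hu} D.A.\ Huse, Corrections to late-stage behavior in spinodal decomposition: Lifshitz--Slyozov scaling and Monte Carlo simulations, Phys.\ Rev.\ B 34 (1986) 7845--7850.

\bibitem{KO} R.V.\ Kohn and F.\ Otto, Upper bounds on coarsening rates, Commun.\ Math.\ Phys.\ 229 (2002) 375--395.

\bibitem{LS} I.M.\ Lifshitz and V.V.\ Slyozov, The kinetics of precipitation from supersaturated solid solutions, J.\ Phys.\ Chem.\ Solids 19 (1961) 35--50.

\bibitem{Li} T.M.\ Liggett, \emph{Interacting Particle Systems}, Springer, 1985.

\bibitem{OV} F.\ Otto and C.\ Villani, Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality, J.\ Funct.\ Anal.\ 173 (2000) 361--400.

\bibitem{Pi} A.\ Pisztora, Surface order large deviations for Ising, Potts and percolation models, Probab.\ Theory Relat.\ Fields 104 (1996) 427--466.

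\bibitem{Qu} J.\ Quastel, Bulk diffusion in a system with site disorder, Ann.\ Probab.\ 34 (2006) 1990--2036.

\bibitem{Ra} A.\ Raoufi, Translation-invariant Gibbs states of the Ising model: general setting, Ann.\ Probab.\ 48 (2020) 760--777.

\bibitem{SY} H.\ Spohn and H.-T.\ Yau, Bulk diffusivity of lattice gases close to criticality, J.\ Stat.\ Phys.\ 79 (1995) 231--241.

\bibitem{Wi} B.\ Widom, Some topics in the theory of fluids, J.\ Chem.\ Phys.\ 39 (1963) 2808--2812.

\bibitem{Za} M.\ Zahradn\'ik, An alternate version of Pirogov--Sinai theory, Commun.\ Math.\ Phys.\ 93 (1984) 559--581.

\end{thebibliography}

\end{document}
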